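\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lessapprox}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sfs}{\mathsf{s}}
\DeclareMathOperator{\hdim}{dim_H}

\title[The dimension of planar distance sets]{The sharp lower bound for the Hausdorff dimension of planar distance sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the distance set of a planar Borel set of Hausdorff dimension $s\le 1$ has Hausdorff dimension at least $s$. This is optimal for every $s$, and is the continuous counterpart of the Guth--Katz theorem on distinct distances. No regularity of the set is assumed. The proof rests on an entropy inequality for pairs of intersecting lines in three-space.
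\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main result}

For $A\subset\R^2$, write $\Delta(A)=\{|x-y|:x,y\in A\}$. Guth and Katz \cite{GK} proved that a finite set spans essentially as many distances as it has points. The corresponding question for Hausdorff dimension goes back to Falconer \cite{Falconer}. For each $s\le1$ he built, from neighborhoods of lattices, a set with $\hdim A=s$ and $\hdim\Delta(A)\le s$. One expects these examples to be extremal.

For $\hdim A>1$ the question has been answered. Shmerkin \cite{Shmerkin} showed that if the Hausdorff and packing dimensions of $A$ coincide, then many pinned distance sets have dimension $1$. His multi-scale method was extended to general sets, with a loss, by Keleti and Shmerkin \cite{KS}; see \cite{GIOW,Stull,IY} for some later advances. Recently OpenAI \cite{OpenAI} proved that $\Delta(A)$ has positive length whenever $\hdim A>1$; see also \cite{BIY,ILLLR}.

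The range $s=\hdim A<1$ has remained open. Here the discretized distance set is sparse, so the conclusion is not one of equidistribution. The elementary lower bound is $s/2$, and the first improvement on it, for $s$ near $1$, came from the work of Katz--Tao and Bourgain \cite{KT,Bourgain}. Shmerkin and Wang \cite{SW} obtained $(s-2+\sqrt{4+s^2})/2$, and extended the theorem of \cite{Shmerkin} to $s=1$. After further work of Fiedler and Stull \cite{FS}, the bound $3s/4$ was proved by Cholak, Cs\"ornyei, Lutz, Lutz, Mayordomo and Stull \cite{CCLLMS}. We prove the sharp bound.

\begin{theorem}\label{thm:main}
Every Borel set $A\subset\R^2$ satisfies
\[
\hdim\Delta(A)\ge\min(\hdim A,1).
\]
\end{theorem}

In fact, the bound holds for any positive proportion of the distances between two sets.

\begin{theorem}\label{thm:measures}
Let $0<s\le1$. Let $\mu,\nu$ be compactly supported probability measures on $\R^2$ that vanish on lines and give mass $O(r^s)$ to every ball of radius $r$. If $Z\subset\R$ is a Borel set with $\hdim Z<s$, then
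\[
(\mu\times\nu)\{(x,y):|x-y|\in Z\}=0.
\]
\end{theorem}

Unlike the bounds in \cite{Shmerkin,SW,FS,CCLLMS}, ours are not pinned, and the sharp pinned statement remains open.

\subsection{About the proof}

The arguments of \cite{Shmerkin,KS} linearize the distance map on small squares and apply a projection theorem in each. A square of side $r$ can be used only down to scale $r^2$, and this is costly when the size of the set varies strongly between scales. We replace squares by a two-parameter family of regions.

As in \cite{ES,GK}, we write $|x-y|=|x'-y'|$ as a relation between $z=(x,x')$ and $\zeta=(y,y')$. It says that $z-\zeta$ is null for a form of signature $(2,2)$ or, through Klein's correspondence, that two lines in $\R^3$ meet. The entropy of the distance is at least the mutual information of $z$ and $\zeta$. To such a pair we attach \emph{cells}, indexed by one scale on the side of $z$ and one on the side of $\zeta$. Each cell can be rescaled to a problem of the same kind.

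We then build a chain of cells along which the information gained pays for all the entropy that is revealed. At each step one side stays still, at a scale where it sees many directions, and the other side advances. If the advancing side cannot be paid for, it is richer than the one that stays still, and the two exchange roles. The main local tool is Lemma \ref{lem:window}, which controls the curvature of the null cone. The process stops only when both sides have dimension above $1$ at all remaining scales. In that case we show, by studying an extremal example, that information is gained at the maximal rate.

Two deep results are used: the Furstenberg set estimate of Ren and Wang \cite{RW}, which builds on work of Orponen and Shmerkin \cite{OS}, and the radial projection theorem of Orponen, Shmerkin and Wang \cite{OSW}. We do not use the theorem of \cite{OpenAI}, but Lemma \ref{lem:derive} is an entropy analogue of the passage to smaller cubes in that paper, which has a precursor in \cite{GSW}. Our formalism is an elementary version of coarse pseudofinite dimension \cite{Hrushovski}. Branching functions of several scales were applied to incidences in \cite{CPZ}, and the use of non-commuting directions in Lemma \ref{lem:window} resembles the high entropy method of \cite{EK}.

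\section{Notation}

Throughout, $N\to\infty$ along a sequence, $\delta=2^{-N}$, and logarithms are to base $2$. All objects may depend on $N$, except exponents such as $a,b,h,\ell,\e$. We write $A\la B$ if $A\le2^{o(N)}B$ uniformly on the probability space, and $A\approx B$ if $A\la B\la A$. \emph{Bounded} means of size $\la1$. The symbols $O(\cdot)$ and $\lesssim$ have their usual meaning.

For $p\in\R^n$ and $w\ge0$, we denote by $p_w$ the corner of the dyadic cube of side $2^{-\lfloor wN\rfloor}$ containing $p$, and call it $p$ \emph{at precision} $w$. On a compact manifold we use a net instead. A line \emph{passes through $p$ at precision $w$} if its distance to $p$ is $\la\delta^w$.

For $C=(C^1,C^2)$ and $D$ in $\R^2$, set $Q(C)=C^1C^2$ and $\langle C,D\rangle=Q(C+D)-Q(C)-Q(D)$.

\section{Preliminaries: entropy, lines, and planes}

\subsection{Uniform variables}

A \emph{variable} is a random variable, depending on $N$, that takes $2^{O(N)}$ values. It is \emph{uniform} if the probabilities of any two of its values have ratio $\la1$, and
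\[
H(U)=\lim N^{-1}\log\#\{\text{values of }U\}
\]
exists. This is also the limit of the Shannon entropy divided by $N$.

\begin{lemma}\label{lem:uniform}
Given countably many variables, one can pass to a subsequence and condition on events of probability $\approx1$ so that all of them become uniform. This does not change $H(U)$ for those $U$ that were already uniform.
\end{lemma}

\begin{proof}
Consider the first $k$ variables $U^i$. Discarding very unlikely values and pigeonholing, we find an event of probability $\eta\ge N^{-O_k(1)}$ on which every value of $U^i$ has original probability in some range $[p_i,2p_i]$. Repeatedly delete from it any set $\{U^i=u\}$ whose remaining probability is positive and below $\eta p_i/2k$. At most $\eta/2$ is deleted in total, and the surviving values of each $U^i$ have probabilities within a factor $N^{O_k(1)}$. Now let $k\to\infty$ slowly. For the last claim, conditioning does not increase the number of values, and multiplies probabilities by $\la1$.
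\end{proof}

We apply this lemma tacitly, to all finite tuples, whenever new variables are introduced. Entropies of variables such as $p_w$ are Lipschitz in $w$, so each such family is handled by countably many values of $w$. Conditional entropy $H(U|W)$ and mutual information $I(U;U'|W)$ are defined as usual and obey Shannon's inequalities. We say that $W$ \emph{determines} $U$ if $H(U|W)=0$. This is so if each value of $W$ is compatible with $\la1$ values of $U$. Variables that determine each other are \emph{equivalent}. We use two operations.

\begin{enumerate}[(A)]
\item \emph{Fixing a value.} If we condition on any value of $W$, each $U$ stays uniform and its entropy becomes $H(U|W)$. In particular, variables with $\la1$ values may be assumed constant.
\item \emph{Copying.} We may adjoin a copy of the probability space that is conditionally independent of it given $W$. The \emph{copy of $U$ over $W$}, say $U'$, has the same entropies as $U$, and $I(U';R|W)=0$ for every old variable $R$.
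\end{enumerate}
Suppose that $W$ includes $p_r$, and that $H(p_{r'}|W)>0$ for all $r'>r$. Then a copy $p'$ over $W$ satisfies
\begin{equation}\label{eq:copy}
|p-p'|\approx\delta^r.
\end{equation}
Indeed, by (A) we may fix the dyadic size of $|p-p'|$, and $H(p'_{r'}|p)>0$ for $r'>r$.

\subsection{Points on lines}

The next lemma is a form of Kaufman's argument \cite{Kaufman}; compare \cite{LS}.

\begin{lemma}\label{lem:kaufman}
Let a line $l$ pass through a bounded $p\in\R^n$ at precision $h$. Suppose that its direction $k$ satisfies $H(k_w|p)\ge tw$ for $w\le h$. If $r$ is the largest number in $[0,h]$ with $H(p_r|l)=0$, then
\[
H(p_h|l)\le H(p_h|p_r)-t(h-r).
\]
\end{lemma}

\begin{proof}
Assume $r<h$ and let $p'$ be a copy of $p$ over $(l,p_r)$. By \eqref{eq:copy}, $(p,p'_h)$ determines $k_{h-r}$. Hence
\[
H(p_h|p_r)\ge H(p'_h|p)\ge H(k_{h-r}|p)+H(p'_h|p,l)\ge t(h-r)+H(p_h|l).\qedhere
\]
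\end{proof}

A \emph{$(\rho,t,C)$-set} is a set of $\rho$-squares, or of $\rho$-tubes, of which a fraction at most $Cr^t$ lies in any ball of radius $r\ge\rho$.

\begin{theorem}[{\cite[Theorem 4.1]{RW}}]\label{thm:RW}
Given $u\in(0,1]$, $t\in(0,2]$ and $\e>0$, there is $\eta>0$ such that the following holds for small $\rho$. Suppose that each square of a $(\rho,t,\rho^{-\eta})$-set in $[0,1]^2$ is met by a $(\rho,u,\rho^{-\eta})$-set of $M$ dyadic $\rho$-tubes. Then the total number of tubes is $\gtrsim M\rho^{\e-\min(t,(t+u)/2,1)}$.
\end{theorem}

Let $l$ be a line through a bounded $p\in\R^2$, with $H(p_r)\ge tr$ and $H(l_r|p)\ge ur$ for $r\le w$. By uniformity, the values of $(p_w,l_w)$ form such a configuration with $\rho=\delta^w$, up to factors $\la1$. Thus
\begin{equation}\label{eq:RW}
I(p_w;l_w)\ge\min\big(t,\tfrac{t+u}2,1\big)\,w.
\end{equation}

\begin{definition}\label{def:broad}
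Let $0<t\le1$. A bounded $p\in\R^2$ is \emph{$t$-broad} if there is $\eta>0$ such that, for all sufficiently small $w>0$, we have $H(p_w)\ge tw$, and there are two random lines $l^1,l^2$, at angle $\approx1$ and passing through $p$ at precision $w$, with $H(p_w|l^i)\ge\eta w$.
\end{definition}

If $H(p_w)\ge(1+\eta)w$ for small $w$, then $p$ is $1$-broad: take the horizontal and vertical lines through $p_w$. The following lemma is the bootstrapping argument of \cite{OSW}.

\begin{lemma}\label{lem:beck}
If $p,p'$ are independent and $t$-broad, then $|p-p'|\approx1$, and the direction $k$ of $p-p'$ satisfies $H(k_w|p)\ge tw$ for all small $w$.
\end{lemma}

\begin{proof}
The first claim holds because $H(p'_w|p)>0$ for all $w>0$. Let $l$ be the line through $p$ and $p'$, and let $u$ be the infimum of $H(k_w|p)/w$ and $H(k_w|p')/w$ over a range of $w$ where Definition \ref{def:broad} holds for both points. By independence,
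\[
H(k_w|p')\ge I(p_w;l_w|p')\ge I(p_w;l_w).
\]
Replace $(l^1,l^2)$ by a copy over $p_w$. One of these lines, $l^i$, makes an angle $\approx1$ with $l$, so $(l^i,l_w)$ determines $p_w$. Then
\[
\eta w\le H(p_w|l^i)=I(p_w;l_w|l^i)\le I(p_w;l_w).
\]
The same holds with $p,p'$ exchanged, so $u>0$. Now \eqref{eq:RW} gives $u\ge\min(t,(t+u)/2)$, that is, $u\ge t$.
\end{proof}

\subsection{Points on planes}

Our last preliminary expresses the $L^2$ smoothing of the Radon transform.

\begin{lemma}\label{lem:planes}
Let $p=(C,S)$ and $p'=(D,T)$ be bounded variables in $\R^2\times\R$ with $|S+T+\langle C,D\rangle|\la\delta^h$. If $H(C_w|p')+H(D_w|p)>2w$ for all $0<w\le h$, then $I(p;p')\ge h$.
\end{lemma}

\begin{proof}
Let $\mu,\nu$ be the laws of $p,p'$, and put $\phi=S+T+\langle C,D\rangle$ and $i(w)=I(p_w;p'_w)$. Counting the values of $(p_w,p'_w)$, we get $(\mu\times\nu)\{|\phi|\la\delta^w\}\gtrapprox\delta^{i(w)}$ for $w\le h$.

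Let $R=\delta^{-r}$, and let $\chi$ be a function with $|\wh\chi|\lesssim1$ and with $\wh\chi$ supported where $R\le|\xi|\le4R$. Put $f(D,T)=\int\chi(\phi)\,d\mu$. By Plancherel in $T$ and a change of variables,
\[
\int_{|D|\la1}\int|f|^2\,dT\,dD\la R^{-2}\int_{|\xi|\la R}|\wh\mu|^2\la R\,\delta^{H(p_r)}.
\]
The same bound holds for $R^{-|\alpha|}\partial^\alpha f$. By Sobolev's inequality, the squares of the suprema of $|f|$ on cubes of side $1/R$ have sum $\la R^4\delta^{H(p_r)}$. Cauchy--Schwarz gives $\int|f|\,d\nu\la R^2\delta^{(H(p_r)+H(p'_r))/2}$.

Majorize the indicator of $|\phi|\la\delta^w$ by a bump with Fourier support in $|\xi|\le\delta^{-w}$, and split the bump into dyadic frequency bands. This yields
\[
i(w)-w\ge\min_{0\le r\le w}\Big(\tfrac12H(p_r)+\tfrac12H(p'_r)-2r\Big).
\]
We have $H(p_r)\ge i(r)+H(C_r|p')$, and likewise for $p'$, so the bracket exceeds $i(r)-r$ when $r>0$. Choose $w\in[0,h]$ to minimize $i(w)-w$. The minimum on the right must then be attained at $r=0$, where it vanishes. Hence $i(h)\ge h$.
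\end{proof}

\section{Null pairs and their cells}

\subsection{Definitions}

Write points of $\R^4$ as $z=(E,C,S)\in\R\times\R^2\times\R$, and let $q(z)=ES+Q(C)$. Give $\R^6$ the quadratic form $(\alpha,z,\alpha')\mapsto\alpha\alpha'+q(z)$. A \emph{symmetry} is an element of its orthogonal group. On the projective quadric of null vectors we use two charts:
\[
(E,C,S)\mapsto[1:E:C:S:-ES-Q(C)],\qquad (F,D,T)\mapsto[F:1:D:-FT-Q(D):T].
\]
Their origins $o,o'$ are the first two coordinate axes. The translations $z\mapsto z+z'$ of the first chart extend to symmetries $\tau_{z'}$. So do the linear isometries of $q$ given by
\[
L_y(E,C,S)=\big(E,\ C-Ey,\ S+\langle C,y\rangle-EQ(y)\big),\qquad y\in\R^2,
\]
which satisfy $L_yL_{y'}=L_{y+y'}$. Two points $z,z'$ of the first chart are orthogonal when $q(z-z')=0$. The pairing of $z=(E,C,S)$ with a point $\zeta=(F,D,T)$ of the second chart is
\begin{equation}\label{eq:Phi}
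\Phi(z,\zeta)=(1-EF)(S+T)+\langle C,D\rangle-EQ(D)-FQ(C).
\end{equation}

A \emph{null pair of length} $\ell>0$ is a pair of variables $z,\zeta$ on the quadric that lie within distance $\la\delta^\ell$ of $go,go'$, for some random bounded symmetry $g$. By Witt's theorem, this means that $z,\zeta$ are at distance $\approx1$ and are orthogonal up to $\la\delta^\ell$. We call $z$ \emph{side 1} and $\zeta$ \emph{side 2}. All statements below also hold with the sides exchanged.

Let $P$ be the plane spanned by $z$ and $\zeta$. The \emph{profiles} of the pair are
\[
G_1(w)=H(P_w|\zeta),\qquad G_2(w)=H(P_w|z),\qquad 0\le w\le\ell.
\]

By (A) we may assume that $g$ is nearly constant. After applying a non-random bounded symmetry, $z$ lies in the first chart and $\zeta$ in the second, with all coordinates at most $1/10$. We use these \emph{normalized} coordinates unless we say otherwise. Define $X,Y\in\R^2$ by
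\[
C=X+EY,\qquad D=Y+FX.
\]
Up to errors $\la\delta^\ell$, the plane $P$ meets the first chart in the line through $z$ with direction $(1,Y,-Q(Y))$. Thus $Y$ parametrizes $P$ given $z$, and $X$ parametrizes $P$ given $\zeta$. So $G_1(w)=H(X_w|\zeta)$ and $G_2(w)=H(Y_w|z)$.

For $a,b\ge0$ with $a+b\le\ell$, consider the symmetry
\[
d_{a,b}=\operatorname{diag}(\delta^{-a},\delta^{-b},1,1,\delta^b,\delta^a).
\]
Its inverse acts on the first chart by $(E,C,S)\mapsto(\delta^{b-a}E,\delta^{-a}C,\delta^{-a-b}S)$. The \emph{cell} $\Gamma_{a,b}$ is the image of the unit ball under $gd_{a,b}$, rounded to a fixed $1$-net in the symmetric space of ellipsoids. Its \emph{level} is $a+b$. Two outcomes have \emph{comparable} cells if $d_{a,b}^{-1}g^{-1}g'd_{a,b}$ is bounded. Each cell is comparable to $\la1$ others.

Up to equivalence, $\Gamma_{a,b}$ does not depend on the choice of $g$. Indeed, $g$ is unique up to a bounded symmetry fixing $o$ and $o'$, and a symmetry $\la\delta^\ell$ from the identity. Conjugation by $d_{a,b}^{-1}$ does not expand the former, and expands the Lie algebra by at most $\delta^{-a-b}$. Entropies involving $\Gamma_{a,b}$ are Lipschitz in $(a,b)$, with an absolute constant.

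\begin{lemma}\label{lem:cells}
Let $a\ge b$. Suppose that $z$ is a bounded point of the first chart and that $P$ has direction $(1,Y,-Q(Y))$ there, with $Y$ bounded. Two outcomes have comparable $(a,b)$-cells if and only if $|Y'-Y|\la\delta^b$ and $L_Y(z'-z)$ lies in the box
\begin{equation}\label{eq:box}
|E|\la\delta^{a-b},\qquad|C|\la\delta^a,\qquad|S|\la\delta^{a+b}.
\end{equation}
\end{lemma}

\begin{proof}
We can write $g=\tau_zL_{-Y}g_1$, up to the errors just discussed, where $g_1$ is bounded and preserves the line $o$ and the plane $o+o'$. The entries of $d_{a,b}$ decrease, so $d_{a,b}^{-1}g_1d_{a,b}$ is bounded and $g_1$ can be dropped. Then $g^{-1}g'=\tau_{L_Y(z'-z)}L_{Y-Y'}$. Conjugation divides the parameters of the translation by the sides of the box, and that of $L$ by $\delta^b$.
\end{proof}

The box \eqref{eq:box} is preserved by $L_y$ when $|y|\la\delta^b$. The lemma shows that $\Gamma_{a,0}$ is equivalent to $z_a$, and that $\Gamma_{a',b}$ determines $\Gamma_{a,b}$ when $a'\ge a\ge b$. Moreover, for $a\ge b$,
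\begin{equation}\label{eq:leaves}
\Gamma_{a,b}\text{ is equivalent to $Y_b$ given $z$, and to $(X_a,E_{a-b})$ given $\zeta$.}
\end{equation}
For the second claim, move one outcome to $z=0$, $Y=0$. Then $\zeta=(F,0,0)$. Any other outcome with the same $\zeta$ has $Y=-FX$, $C=(1-EF)X$ and $S=O(|X|^2)$, up to $\la\delta^\ell$.

A \emph{chain} $\Gamma$ is a finite tuple of cells whose indices $a$ and $b$ are both non-decreasing. Its level is that of its last cell. Put
\[
V=H(\Gamma),\qquad c_1=H(\Gamma|\zeta),\qquad c_2=H(\Gamma|z),\qquad J=V-c_1-c_2.
\]
For a single cell we write $V(a,b)$, and so on. Since $(z,\zeta)$ determines $\Gamma$,
\begin{equation}\label{eq:split}
I(z;\zeta)=J(\Gamma)+I(z;\zeta|\Gamma).
\end{equation}
If $\Gamma$ ends with $\Gamma_{a,b}$, then
\begin{equation}\label{eq:chain-bounds}
V(\Gamma)\ge V(a,b),\qquad c_1(\Gamma)\ge G_1(a),\qquad c_2(\Gamma)\ge G_2(b).
\end{equation}

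\subsection{Three ways to obtain new pairs}

\emph{Zooming.} Let $a+b<\ell$. Fix a value of $\Gamma_{a,b}$, take the symmetry $g_0$ of one outcome, and apply $\gamma=(g_0d_{a,b})^{-1}$ to $z$ and $\zeta$. The result is a null pair of length $\ell-a-b$, with bounded symmetry $\gamma gd_{a,b}$. Its mutual information is $I(z;\zeta|\Gamma_{a,b})$, and its $(a',b')$-cell is equivalent to $\Gamma_{a+a',b+b'}$. Thus $V,c_1,c_2$ and $J$ add up under successive zooms. On the planes through $\zeta$, the map $\gamma$ acts as dilation of $X$ by $\delta^{-a}$, composed with bounded symmetries, and similarly for $Y$. So for $a\ge b$ the new profiles are
\begin{equation}\label{eq:zoom}
H(X_{a+w}|X_a,E_{a-b},\zeta)\qquad\text{and}\qquad G_2(b+w)-G_2(b).
\end{equation}

\begin{lemma}[Resampling]\label{lem:resample}
Let $v=a+b>0$. There is a null pair of length $v$ with mutual information $J(a,b)$, and with the same function $V$ on levels at most $v$.
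\end{lemma}

\begin{proof}
Assume $a\ge b$. Let $(\wt z,\wt\zeta)$ be a copy of $(z,\zeta)$ over $\Gamma_{a,b}$, and consider $(z,\wt\zeta)$. Move $\wt z$ and $\wt Y$ to $0$. Then $\wt\zeta=(F,0,0)$ up to $\la\delta^\ell$, and $z$ lies in \eqref{eq:box}. Hence $|\Phi(z,\wt\zeta)|\la\delta^v$, and the coordinates $X,Y$ of the new pair are $\la\delta^a$.

Let $a'+b'\le v$. If $b'\le\min(a',b)$, Lemma \ref{lem:cells} shows that the new $(a',b')$-cell is comparable to that of $(z,\zeta)$. In the other cases it is comparable to that of $(\wt z,\wt\zeta)$. Indeed, if $a'\ge b'>b$, then $b'\le a$ and the $(a',b')$-box contains \eqref{eq:box}. If $a'<b'$, then $a'\le a$ and the cell depends only on $\wt\zeta$ and $X_{a'}$. So $V$ is preserved. Also $(z,\wt\zeta)$ determines $\Gamma_{a,b}$, and conditional independence gives $I(z;\wt\zeta)=J(a,b)$.
\end{proof}

\begin{lemma}[Derived pair]\label{lem:derive}
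Let $a\ge b>0$ and $e=a-b$. Suppose that $H(E_{e'}|\Gamma_{a,b})>0$ for all $e'>e$. Then there is a null pair of length $2b$ whose two profiles equal $G_2$ on $[0,b]$, whose mutual information is
\[
I^*=V(a,b)-H(z_e)-2G_2(b),
\]
and whose cell entropies are $V^*(a',b')=V^*(b',a')=V(e+a',b')-H(z_e)$ for $a'\ge b'$.
\end{lemma}

\begin{proof}
The cell determines $z_e$. Fix its value, and let $(z^*,\zeta^*)$ be a copy of $(z,\zeta)$ over $\Gamma_{a,b}$. The vector $L_Y(z^*-z)$ lies in \eqref{eq:box}, and its first coordinate is $\approx\delta^e$ by \eqref{eq:copy}. Dilate the cube $z_e$ by $\delta^{-e}$. Then $|z^*-z|\approx1$ and $|q(z^*-z)|\la\delta^{2b}$, so $(z,z^*)$ is a null pair of length $2b$. Its null direction agrees at precision $b$ with those given by $Y$ and $Y^*$. This gives the profiles. By Lemma \ref{lem:cells}, it also identifies the $(a',b')$-cell with $\Gamma_{e+a',b'}$ when $a'\ge b'$; for the other cells we exchange $z$ and $z^*$. Finally $(z,z^*)$ determines $\Gamma_{a,b}$, so $I^*=H(\Gamma_{a,b}|z_e)-2H(\Gamma_{a,b}|z)$.
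\end{proof}

\section{Broad scales, and the growth of entropy}

\subsection{A local inequality}

A scale $b\in(0,\ell)$ is \emph{$t$-broad for side 2} if $\delta^{-b}(Y-Y_b)$ is $t$-broad once the value of $(z,Y_b)$ is fixed. For side 1 we use $X$ and $\zeta$. \emph{Broad} means $t$-broad for some $t>0$. Broadness can be checked in any smooth bounded parametrization of the planes through $z$, because a change of parametrization is affine on a $\delta^b$-square up to errors $\la\delta^{2b}$. If $G_2'(b)>1$, then $b$ is $1$-broad.

\begin{lemma}\label{lem:window}
Let $0<\beta<\ell/10$. The following holds for all $b\in(0,\beta)$ that are $t$-broad for side 2, with countably many exceptions. For arbitrarily small $h$, one can tile $[2\beta,\ell-b]$, apart from two end pieces shorter than $h$, by windows $[a,a+h]$, and find $\e_a\ge0$ with $\sum_a\e_a=O(\beta)$, so that each window has the two properties below. We write $e=a-b$, and $\Delta$ for the increment from $(a,b)$ to $(a+h,b)$.
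\begin{enumerate}[\rm(i)]
\item Let $p=\delta^{-a}(X-X_a)$ and $U=(\zeta,X_a,E_{e+h})$. There are lines $l^1,l^2$ through $p$ at precision $h$, whose directions satisfy $H(k^i_w|z,\zeta)\ge tw$ for $w\le h$, such that
\[
\Delta V\ge2\Delta c_1-H(p_h|l^1,U)-H(p_h|l^2,U)-\e_a.
\]
\item If $t=1$, $r\le h$ and $H(E_{e+r}|X_a,E_e,\zeta)>\e_a$, then
\[
\Delta V\ge2H(E_{e+h}|X_a,E_e,\zeta)+2(h-r)-\e_a.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: for typical $b$, the three coordinates are nearly independent.} Put $\bar Y=Y_\beta$, $(E,\bar C,\bar S)=L_{\bar Y}z$ and
\[
\Pi=(\bar Y,E_e,\bar C_{e+b},\bar S_{e+2b}).
\]
By Lemma \ref{lem:cells}, $\Pi$ is equivalent to $(\Gamma_{e+b,b},\bar Y)$. Let $W=(\se,\sx,\sfs)$ be
\[
\big(\delta^{-e}(E-E_e),\ \delta^{-e-b}(\bar C-\bar C_{e+b}),\ \delta^{-e-2b}(\bar S-\bar S_{e+2b})\big).
\]
These variables, and linear combinations of them, are taken at precision $h$. Set
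\[
\Theta(b,h)=\frac1h\int_0^\ell\big(I(\se;\sx,\sfs|\Pi)+I(\sfs;\se,\sx|\Pi)\big)\,de.
\]
Take finitely many values of $b$, at least $h$ apart. For fixed $e$, the variable $(\bar C_{e+b},\bar S_{e+2b})$ becomes finer as $b$ increases. By the chain rule, the first informations have sum at most $H(\se)\le h$. For fixed $v=e+2b$, the variable $(E_{v-2b},\bar C_{v-b})$ becomes finer as $b$ decreases, so the second informations also have sum at most $h$. Hence $\sum_b\Theta(b,h)\le3\ell$.

It follows that $\liminf_{h\to0}\Theta(b,h)=0$ for all but countably many $b$. Fix such a $t$-broad $b$ and a small $h<\beta-b$ with $\Theta(b,h)\le\beta$. By averaging, we can place the tiling so that the two informations have sum at most $\beta$ over all windows.

\emph{Step 2: a second frame.} Let $\zeta'$ be a copy of $\zeta$ over $(z,Y_b)$, with associated $\bar Y',\Pi',W'$. Put $u=\delta^{-b}(\bar Y'-\bar Y)$. By Lemma \ref{lem:beck}, $|u|\approx1$, and the direction $k$ of $u$ has $H(k_w|z,\zeta)\ge tw$ for $w\le h$. Let $\Pi^+=(\Pi,\bar Y')$, which is equivalent to $(\Pi',\bar Y)$. Let $\epsilon$ be the sum of the two informations from Step 1 and of
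\[
I(W;\bar Y'|\Pi)+I(W;\bar Y'|\Pi,\zeta)+I(W';\bar Y|\Pi').
\]
By the chain rule, each of these three terms has sum at most $2\beta$ over all windows. We take $\e_a$ to be a large constant times $\epsilon$, and write $\simeq$ and $\succeq$ for relations that hold up to $O(\epsilon)$.

Given $\Pi^+$, the variable $W'$ is a translate of
\[
(\se,\sx',\sfs')=\big(\se,\ \sx-\se u,\ \sfs+\langle\sx,u\rangle-\se Q(u)\big).
\]
Each of the triples $(\se,\sx,\sfs)$ and $(\se,\sx',\sfs')$ is then independent up to $O(\epsilon)$. Let $\pi_1$ be projection along $u$, and let $\pi_2=\langle\cdot,u\rangle$. With all entropies conditioned on $\Pi^+$,
\begin{align*}
H(\sx)&\simeq H(\sx'|\se)\simeq H(\sx')\ge H(\pi_1\sx)+H(\sx'|\sx)\simeq H(\pi_1\sx)+H(\se),\\
H(\sfs)&\simeq H(\sfs'|\se,\sx')\simeq H(\sfs')\ge H(\sfs'|\se,\sfs)\simeq H(\pi_2\sx).
\end{align*}
Since $\Delta V\ge H(W|\Pi^+)$, we conclude that
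\begin{equation}\label{eq:window}
\Delta V\succeq2H(\se|\Pi^+)+H(\pi_1\sx|\Pi^+)+H(\pi_2\sx|\Pi^+).
\end{equation}

\emph{Step 3: proof of \textup{(i)}.} As $a\ge\beta$, the pair $(\Pi,\zeta)$ is equivalent to $(X_a,E_e,\zeta)$. Also
\[
\bar C=X+E(Y-\bar Y),\qquad Y=D-FX.
\]
So when $(\Pi,\zeta)$ is fixed, the variation of $\bar C$ is $1-EF$ times that of $X$, with an error $\la\delta^{e+\beta}\le\delta^{a+h}$. As $e\ge h$, it follows that $\sx$ is the image of $p$ under a known homothety, at precision $h$. In particular $\Delta c_1=H(\se,\sx|\Pi,\zeta)$. Let $l^i$ be the line through $p$ that corresponds to the level line of $\pi_i$ through $\sx$. Then
\[
H(\pi_i\sx|\Pi^+)\ge H(\sx|\Pi^+,\se,\zeta)-H(p_h|l^i,U),\qquad H(\se|\Pi^+)\ge H(\se|\Pi^+,\zeta).
\]
Inserting these in \eqref{eq:window} gives (i).

\emph{Step 4: proof of \textup{(ii)}.} Fix the value of $\Pi$. The line $l\subset\R^3$ through $(\se,\sx)$ with direction $(1,u)$ is determined by $(\sx',u)$. Hence $H(\se_w|l)\succeq H(\se_w)$ for $w\le h$, and the hypothesis gives $H(\se_r|l)>0$. Lemma \ref{lem:kaufman}, at precision $w\in[r,h]$, yields $H(\se_w,\sx_w)\succeq H(\se_w)+w-r$. Thus $H(\sx_w)\succeq w-r$ for all $w\le h$. Now apply Lemma \ref{lem:kaufman} to $\sx$ and the level line of $\pi_i$. For some $w\le h$,
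\[
H(\pi_i\sx|\bar Y')\succeq H(\sx_w)+h-w\succeq h-r.
\]
Inserting this in \eqref{eq:window} gives (ii).
\end{proof}

\subsection{Entropy along null lines}

The next lemma concerns entropy of $z$ that lies along the null line joining it to $\zeta$. When side 2 is rich, such entropy is counted twice in the entropy of $z$.

\begin{lemma}\label{lem:growth}
Let $0<L\le\ell$ and assume that:
\begin{enumerate}[\rm(a)]
\item $G_2(w)>w$ for all small $w>0$;
\item every null pair of length $\ell'\le L$ whose two profiles are at least $G_2$ has mutual information at least $2\ell'-G_2(\ell')$.
\end{enumerate}
Put $K(e)=H(z_e)-2e$ and $\sigma(e)=H(E_e|X_L,\zeta)$. Let $w\le L$, and let $e_0$ be the largest $e\le w$ with $\sigma(e)=0$. Then
\[
K(w)\ge K(e_0)+2\sigma(w).
\]
\end{lemma}

\begin{proof}
Let $\Sigma\subset[0,L]$ be the support of $d\sigma$. We first show that
\begin{equation}\label{eq:growth1}
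K(e')\ge K(e)\qquad\text{if }e\in\Sigma\text{ and }e<e'\le L.
\end{equation}
By continuity, we may assume that $\sigma>\sigma(e)$ to the right of $e$. Fix the value of $z_e$, and let $z^*$ be a copy of $z$ over $(\zeta,X_L)$. By \eqref{eq:copy}, $|E^*-E|\approx\delta^e$. Up to an error $\la\delta^L$, we have $z^*-z=(E^*-E)(1,Y,-Q(Y))$. After dilation by $\delta^{-e}$, the points $z_{e'},z^*_{e'}$ therefore form a null pair of length $e'-e$ whose profiles are at least $G_2$. By (b),
\[
H(z^*_{e'}|z_e)=I(z_{e'};z^*_{e'}|z_e)+H(z^*_{e'}|z_{e'})\ge2(e'-e),
\]
since the last entropy is at least $G_2(e'-e)$. This is \eqref{eq:growth1}.

Next we show that
\begin{equation}\label{eq:growth2}
K'\ge2\sigma'\qquad\text{almost everywhere on }\{\sigma'>0\}.
\end{equation}
Fix $0<e_1<e_2<L$ and $\eta\in(0,1)$, and let $Z=[e_1,e_2]\cap\{\sigma'>\eta\}$. By (a), the set $\{G_2'>1\}$ has positive measure in every $(0,\beta)$. So we can apply Lemma \ref{lem:window} with $t=1$ and $\beta$ small. Call a window \emph{active} if $[e,e+h]\subset[e_1,e_2]$ and
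\[
\sigma(e+\eta h)-\sigma(e)\ge\eta^2h>\e_a.
\]
By Lebesgue's differentiation theorem, for small $h$ the intervals $[e,e+h]$ of the active windows cover $Z$ up to measure $O(\beta/\eta^2)$. Since $a\le L$, we have $H(E_{e+r}|X_a,E_e,\zeta)\ge\sigma(e+r)-\sigma(e)$. Use Lemma \ref{lem:window}(ii) with $r=\eta h$ on the active windows, and $\Delta V\ge0$ on the others. As $V(e+b,b)=H(z_e)+O(\beta)$, we get
\[
H(z_{e_2})-H(z_{e_1})\ge\int_Z(2\sigma'+2-2\eta)-O(\beta/\eta^2).
\]
Letting $\beta\to0$ and then $\eta\to0$ proves \eqref{eq:growth2}.

By \eqref{eq:growth1} and \eqref{eq:growth2}, $K'\ge2\sigma'$ almost everywhere on $\Sigma$. By \eqref{eq:growth1}, $K$ has a non-negative increment over each component of $(e_0,w)\setminus\Sigma$. Adding these contributions proves the lemma.
\end{proof}

\section{An incidence theorem for null pairs}

Call a null pair \emph{non-degenerate} if one of its sides has uncountably many broad scales in every interval $(0,\beta)$. This section proves the following theorem.

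\begin{theorem}\label{thm:incidence}
Every non-degenerate null pair of length $\ell$ satisfies
\[
I(z;\zeta)\ge\min_{a+b\le\ell}\big(G_1(a)+G_2(b)+\ell-a-b\big).
\]
\end{theorem}

Some hypothesis is needed: two independent lines from opposite rulings of a hyperboloid always meet.

\subsection{A loss exponent}

For a null pair of length $\ell$, put
\[
m=\min_{a+b\le\ell}\big(V(a,b)-2(a+b)\big)\le0.
\]
Let $\kappa\in[0,1]$ be the least non-negative number such that all null pairs, degenerate or not, satisfy
\begin{equation}\label{eq:kappa}
I(z;\zeta)\ge(1-\kappa)\ell+m.
\end{equation}
Write $\wh G_i(w)=G_i(w)-(1+\kappa)w$. We first prove Theorem \ref{thm:incidence} with a loss depending on $\kappa$, and then use the result to show that $\kappa=0$.

\begin{prop}\label{prop:chain}
Every non-degenerate null pair of length $\ell$ satisfies
\begin{align}
I(z;\zeta)&\ge(1-\kappa)\ell+m/2,\label{eq:half}\\
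I(z;\zeta)&\ge(1-\kappa)\ell+\min_{a+b\le\ell}\big(\wh G_1(a)+\wh G_2(b)\big).\label{eq:profiles}
\end{align}
\end{prop}

\subsection{Finding a balanced chain}

The \emph{balance} of a chain of level $v$ is
\[
B=J-c_1-c_2+2\kappa v=2J-V+2\kappa v=V-2c_1-2c_2+2\kappa v.
\]
It adds up under successive zooms. We say that side $i$ has \emph{reach} $L>0$ if $\wh G_i>0$ on $(0,\min(L,\ell))$.

\begin{lemma}\label{lem:jump}
Suppose that both sides have reach $L\le\ell$. Then $J(a,b)\ge(1-\kappa)(a+b)$ whenever $a+b\le L$. If moreover $\wh G_1(L)=0$, then $B(L,0)\ge0$.
\end{lemma}

\begin{proof}
Let $L'<L$, and let $j$ be the minimum of $J(a,b)-(1-\kappa)(a+b)$ over $a+b\le L'$. Suppose that $j<0$. Resample at a minimizing cell and apply \eqref{eq:kappa}. For some $(a,b)$ with $a+b\le L'$ we obtain, using \eqref{eq:chain-bounds},
\[
j\ge V(a,b)-2(a+b)\ge J(a,b)-(1-\kappa)(a+b)+\wh G_1(a)+\wh G_2(b).
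\]
The right side is $0$ if $a=b=0$, and exceeds $j$ otherwise. This contradiction proves the first claim.

The first claim and \eqref{eq:split}, applied to other pairs, verify hypothesis (b) of Lemma \ref{lem:growth}; (a) is clear. The first claim also gives $K(e_0)\ge J(e_0,0)+G_1(e_0)-2e_0\ge0$. So $V(L,0)\ge2L+2\sigma(L)$. Since $c_1(L,0)=G_1(L)+\sigma(L)=(1+\kappa)L+\sigma(L)$ and $c_2(L,0)=0$, we get $B(L,0)\ge0$.
\end{proof}

The next lemma says that side 1 can advance until it becomes broader than side 2.

\begin{lemma}\label{lem:advance1}
Let $\eta>0$ and $\beta<\ell/10$. Suppose that side 2 has uncountably many $t$-broad scales in $(0,\beta)$. Then there is a cell, of level $v$ say, with $B\ge-2\eta v-O(\beta)$ and with one of the following properties.
\begin{enumerate}[\rm(1)]
\item $v\ge\ell-\beta$.
\item After zooming into the cell, uncountably many $r\in(0,\beta)$ are $\min(t+\eta,1)$-broad for side 1 and satisfy $G_1(r+w)-G_1(r)\ge(t+\kappa+\eta)w$ for small $w$.
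\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:window}, and call a window \emph{bad} if $H(p_h|l^i,U)>(\kappa+\eta)h$ for some $i$. Since $c_2(a,b)=G_2(b)$ is constant in $a$, on every other window $\Delta B\ge-2\eta h-\e_a$. The balance at the start of the tiling is $O(\beta)$. If no window is bad, the end of the tiling satisfies (1). Otherwise let $[a,a+h]$ be the first bad window. We check (2) for $\Gamma_{a,b}$.

The Lipschitz function $r\mapsto H(p_r|l^i,U)$ has derivative greater than $\kappa+\eta$ on a subset of $(0,h)$ of positive measure. Take $r$ in this subset, fix the value of $(\zeta,X_{a+r},E_e)$, and put $\wt p=\delta^{-r}(p-p_r)$. For small $w$ we have $H(\wt p_w|l^i)\ge(\kappa+\eta)w$. Lemma \ref{lem:kaufman} then gives $H(\wt p_w)\ge(t+\kappa+\eta)w$. A copy of $l^i$ over $(z,\zeta)$ has the same properties as $l^i$, and makes an angle $\approx1$ with it by \eqref{eq:copy}. So $\wt p$ is $\min(t+\eta,1)$-broad. In view of \eqref{eq:zoom}, this is (2).
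\end{proof}

Once one side has positive reach, the other can advance until it has almost the same reach.

\begin{lemma}\label{lem:advance2}
Suppose that side 2 has reach $L$. Let $0<L'<L$ and $\e>0$. There is a cell with $B\ge-\e$ such that either its level is $\ell$, or both sides have reach $L'$ after zooming into it.
\end{lemma}

\begin{proof}
Let $\beta$ be small, with $2\beta\le L-L'$, and put $L''=\min(L,\ell)-\beta$. The function $b\mapsto\min_{[b,L'']}\wh G_2$ is Lipschitz, vanishes at $0$, and is positive afterwards. So its derivative is positive on a subset of $(0,\beta)$ of positive measure. Almost every $b$ in this subset has $\wh G_2'(b)>0$, hence is $1$-broad, and satisfies $\wh G_2>\wh G_2(b)$ on $(b,L'']$. Fix such a $b$ to which Lemma \ref{lem:window} applies. By \eqref{eq:zoom}, side 2 has reach $L'$ after zooming into any $\Gamma_{a,b}$ with $a\ge2\beta$.

Suppose that none of these cells satisfies the conclusion. For $2\beta\le a\le\ell-b$, let $M(a)=\max_{a'\ge a}B(a',b)$. This non-increasing Lipschitz function starts above $-O(\beta)$ and ends below $-\e$. Let $Z=\{M'<0,\ M\ge-\e\}$. For $a\in Z$ we have $B(a,b)=M(a)>B(a',b)$ for all $a'>a$. Also
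\begin{equation}\label{eq:drop}
\int_Z\partial_aB=\int_ZM'\le-\e+O(\beta).
\end{equation}

Zoom into $\Gamma_{a,b}$, where $a\in Z$. By assumption, side 1 does not have reach $L'$. If it had any positive reach, Lemma \ref{lem:jump} at the first positive zero $w$ of $\wh G_1$ would give $B(a+w,b)\ge B(a,b)$, which is false. Hence, in the original pair,
\[
H(X_{a+w}|X_a,E_{a-b},\zeta)\le(1+\kappa)w\qquad\text{for arbitrarily small }w.
\]

Now consider a window $\omega=[a,a+h]$ of Lemma \ref{lem:window}, and let $g(r)=H(p_r|U)$. Conditioning lowers entropy, so $g'(r)\le1+\kappa$ for almost every $r$ with $a+r\in Z$. Elsewhere $g'\le2$. By Lemma \ref{lem:kaufman},
\[
H(p_h|l^i,U)\le\int_0^h(g'-1)_+\le\kappa h+|\omega\setminus Z|,
\]
and so $\Delta B\ge-2|\omega\setminus Z|-\e_a$. Sum over the windows with $|\omega\setminus Z|\le h/2$. Their union converges to $Z$ in measure as $h\to0$. Therefore $\int_Z\partial_aB\ge-O(\beta)$, which contradicts \eqref{eq:drop} for small $\beta$.
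\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chain}]
By \eqref{eq:split}, \eqref{eq:chain-bounds} and the first two expressions for $B$, it suffices to find, for each $\e>0$, a chain $\Gamma$ of some level $v$ with
\begin{equation}\label{eq:goal}
B(\Gamma)\ge-\e,\qquad I(z;\zeta|\Gamma)\ge(1-\kappa)(\ell-v)-\e.
\end{equation}
We build it by successive zooms. We stop if the remaining length drops to $\e$ or less, since the second inequality is then trivial.

Let $\eta$ be small and $\beta=\eta^2$. By non-degeneracy, Lemma \ref{lem:advance1} applies to one side with some $t>0$. Apply it repeatedly, exchanging the sides each time. Within $1/\eta+2$ steps we have applied it with $t=1$. At that point one profile satisfies $G_i(r+w)-G_i(r)>(1+\kappa)w$ for some $r<\beta$ and all small $w$. Zoom into $\Gamma_{r,r}$. Now one side has some reach $L>0$. The total balance so far is at least $-O(\eta(1+\ell))\ge-\e/2$.

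Next we proceed in rounds. In each round, Lemma \ref{lem:advance2} leads to a pair in which both sides have reach $L'$, where $L'$ decreases slightly from round to round and stays above $L/2$. If both $\wh G_i$ are positive on the interior of the remaining range, Lemma \ref{lem:jump} gives the second inequality in \eqref{eq:goal}, and we stop. Otherwise let $w\ge L'$ be the first positive zero of either function, say of $\wh G_1$, and zoom into $\Gamma_{w,0}$. By Lemma \ref{lem:jump} this does not decrease the balance, and side 2 keeps reach $L'$. There are at most $2\ell/L+1$ rounds. We can therefore keep the total loss from Lemma \ref{lem:advance2} below $\e/2$.
\end{proof}

\subsection{The loss exponent vanishes}

\begin{proof}[Proof of Theorem \ref{thm:incidence}]
By \eqref{eq:profiles} it suffices to show that $\kappa=0$. Suppose that $\kappa>0$.

\emph{Step 1: an extremal pair.} Take a sequence of null pairs for which $(I(z;\zeta)-m)/\ell\to1-\kappa$. Rescaling $N$, we may assume that they have length $1$. Normalize them, and round $z$ and $\zeta$ to precision $1$. This preserves $V$ and does not increase the mutual information. From the $j$-th pair take one very large $N$, for which the factors $2^{o(N)}$ and the limits defining $H$ are controlled up to $1/j$ in the exponent, for $z$, $\zeta$, $(z,\zeta)$ and the first $j$ cells with rational indices. The functions $V$ are uniformly Lipschitz. So a subsequence of this diagonal sequence is a null pair of length $1$ with
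\[
I:=I(z;\zeta)=1-\kappa+m.
\]
By Lemma \ref{lem:resample} and \eqref{eq:kappa}, $J(a,b)\ge(1-\kappa)(a+b)+m$. Hence
\begin{equation}\label{eq:remaining}
I(z;\zeta|\Gamma_{a,b})\le(1-\kappa)(1-a-b).
\end{equation}
In particular $J(a,1-a)=I$. For $1/2\le a\le1$, write $e(a)=2a-1$ and
\[
\psi(a)=c_1(a,1-a)-G_2(1-a)-e(a).
\]
Exchanging the sides if necessary, assume that $\psi(1/2)\le0$.

\emph{Step 2: counting along level $1$.} We claim that for $1/2\le a<a'\le1$,
\begin{equation}\label{eq:count}
\psi(a')\le\psi(a)+H(E_{e(a')}|X_a,E_{e(a)},\zeta).
\end{equation}
Let $g(r)=H(X_r|E_{e(a')},\zeta)$. By \eqref{eq:leaves} and the chain rule, it suffices to show that $g'(r)+G_2'(1-r)\le2$ wherever both derivatives exist in $(a,a')$.

Suppose that this fails at $r$, and choose $\gamma<G_2'(1-r)$ with $g'(r)+\gamma>2$. Minimize $G_2(x)-\gamma x$ on a short interval ending at $1-r$. The minimizer has the form $b=1-r-h$ with $h>0$ small, and
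\begin{equation}\label{eq:super}
g(r+w)-g(r)+G_2(b+w)-G_2(b)>2w\qquad(0<w\le h).
\end{equation}
We may assume that $r-b+h\le e(a')$. Fix the values of $\Gamma_{r,b}$ and $E_{e(a')}$, and move one outcome to $z=0$, $Y=0$. Then
\[
|E|\la\delta^{r-b+h},\qquad|C|\la\delta^r,\qquad|S|\la\delta^{r+b},\qquad|D|\la\delta^b.
\]
By \eqref{eq:Phi}, $|T|\la\delta^{r+b}$ and $|S+T+\langle C,D\rangle|\la\delta=\delta^{r+b+h}$. Moreover $|C-X|\la\delta^{r+h}$ and $|D-Y|\la\delta^{b+h}$. So \eqref{eq:super} allows us to apply Lemma \ref{lem:planes} to $(\delta^{-r}C,\delta^{-r-b}S)$ and $(\delta^{-b}D,\delta^{-r-b}T)$. As $E$ is a function of $z$, we obtain
\[
I(z;\zeta|\Gamma_{r,b})\ge I(z;\zeta|\Gamma_{r,b},E_{e(a')})\ge h.
\]
This contradicts \eqref{eq:remaining}, and \eqref{eq:count} follows.

\emph{Step 3: derived pairs.} For $\lambda\ge0$, let $a_\lambda$ be the largest $a$ with $\psi(a)\le\lambda$, and let $e_\lambda=e(a_\lambda)$. As before, $K(e)=H(z_e)-2e$. Suppose first that $a_\lambda<1$. By \eqref{eq:count} and maximality,
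\begin{equation}\label{eq:pencil}
H(E_{e'}|X_{a_\lambda},E_{e_\lambda},\zeta)>0\qquad\text{for all }e'>e_\lambda.
\end{equation}
Thus Lemma \ref{lem:derive} applies to the cell $(a_\lambda,1-a_\lambda)$. The derived pair has length $1-e_\lambda$. Using $J(a_\lambda,1-a_\lambda)=I$, we find that its invariants satisfy
\begin{equation}\label{eq:derived}
I=I^*+K(e_\lambda)+e_\lambda-\psi(a_\lambda),\qquad m^*\ge m-K(e_\lambda).
\end{equation}
Applying \eqref{eq:kappa} to it gives
\begin{equation}\label{eq:psi}
\psi(a_\lambda)\ge\kappa e_\lambda.
\end{equation}
This also holds if $a_\lambda=1$, because then $I=V(1,0)-1-\psi(1)\ge1+m-\psi(1)$.

Taking $\lambda=0$ in \eqref{eq:psi}, we find $a_0=1/2$ and $\psi(1/2)=0$. The derived pair at this cell has length $1$, $I^*=I$ and $m^*\ge m$. Zoom into its cell $(w,w)$, where $w<1/2$. By \eqref{eq:split}, \eqref{eq:chain-bounds} and \eqref{eq:kappa},
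\[
1-\kappa+m\ge\big(V^*(w,w)-2G_2(w)\big)+(1-\kappa)(1-2w)+m-\big(V^*(w,w)-4w\big).
\]
That is,
\begin{equation}\label{eq:rich}
G_2(w)\ge(1+\kappa)w\qquad(0\le w\le1/2).
\end{equation}

\emph{Step 4: the contradiction.} Since $\kappa>0$, a pair with a profile that is at least $G_2$ near $0$ is non-degenerate. Hence \eqref{eq:profiles} and \eqref{eq:rich} verify the hypotheses of Lemma \ref{lem:growth} with $L=1/2$. By \eqref{eq:pencil} with $\lambda=0$, the function $\sigma(e)=H(E_e|X_{1/2},\zeta)$ is positive for $e>0$. So $K(e)\ge2\sigma(e)$ for $e\le1/2$.

Take $\lambda=\kappa/2$. Then $0<e_\lambda\le1/2$, by the continuity of $\psi$ and \eqref{eq:psi}. By \eqref{eq:count},
\[
\psi(a_\lambda)\le\sigma(e_\lambda)\le K(e_\lambda)/2.
\]
The derived pair at $a_\lambda$ is non-degenerate, so we may use \eqref{eq:half} in \eqref{eq:derived}:
\begin{align*}
I&\ge(1-\kappa)(1-e_\lambda)+\tfrac12\big(m-K(e_\lambda)\big)+K(e_\lambda)+e_\lambda-\psi(a_\lambda)\\
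&\ge1-\kappa+\tfrac12m+\kappa e_\lambda.
\end{align*}
Since $m\le0$, this exceeds $1-\kappa+m=I$, which is absurd.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Both theorems of the introduction follow from a statement at a single scale.

\begin{prop}\label{prop:distance}
Let $0<s\le1$. Let $x,y$ be bounded variables in $\R^2$, rounded to precision $1$, with $|x-y|\approx1$ and $I(x;y)=0$. Suppose that $\theta=(x-y)/|x-y|$ satisfies
\[
H(\theta_w|x)\ge sw,\qquad H(\theta_w|y)\ge sw\qquad(0\le w\le1).
\]
If $\rho$ is $|x-y|$ at precision $1$, then $H(\rho)\ge s$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:measures} (assuming Proposition \ref{prop:distance})]
Suppose that Theorem \ref{thm:measures} fails, and fix $\hdim Z<u<s'<s$. Restricting and normalizing the measures, we may assume that their supports are disjoint.

We use the radial projection theorem in the following form \cite[Corollary 2.22]{OSW}. For measures as in Theorem \ref{thm:measures} with disjoint supports, and for $s'<s$, there are Borel sets $\Omega$ of $\mu\times\nu$-measure arbitrarily close to $1$ such that
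\begin{equation}\label{eq:thin}
\nu\{y\in\mathbf T:(x,y)\in\Omega\}\le C_\Omega\,r^{s'}
\end{equation}
for every $x$ and every tube $\mathbf T$ of width $r$ containing $x$, and likewise with the roles of $x$ and $y$ exchanged.

We may shrink $\Omega$ to a set of positive measure on which $|x-y|\in Z$. Cover $Z$ by arbitrarily short dyadic intervals, the $u$-th powers of whose lengths have sum at most $1$. By pigeonholing, for infinitely many $N$ there is $\Omega_N\subset\Omega$ of measure $\gtrsim N^{-2}$ on which the distances lie in $2^{uN}$ intervals of length $2^{-N}$. Sample $(x,y)$ from $\Omega_N$, round to precision $1$, and apply Lemma \ref{lem:uniform}. This shrinks $\Omega_N$ but leaves its measure $\approx1$. Clearly $H(\rho)\le u$.

The law of $(x,y)$ has density $\la1$ with respect to a product measure, so $I(x;y)=0$. Let $n(x)$ be the $\nu$-measure of the fiber of $\Omega_N$ over the unrounded point $x$. By \eqref{eq:thin}, each value of $\theta_w$ has conditional probability $\lesssim\delta^{s'w}/n(x)$. The expectation of $1/n(x)$ is $\la1$, so Jensen's inequality gives $H(\theta_w|x)\ge s'w$. The same holds for $y$. Proposition \ref{prop:distance} now gives $H(\rho)\ge s'>u$. This contradiction proves Theorem \ref{thm:measures}.

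For Theorem \ref{thm:main}, let $0<s<\min(\hdim A,1)$, and let $\mu$ be an $s$-Frostman measure on a compact subset of $A$. If $\mu$ charges a line, then $A$ meets that line in a set of dimension at least $s$, so $\hdim\Delta(A)\ge s$. Otherwise we apply Theorem \ref{thm:measures} with $\nu=\mu$ and $Z=\Delta(\operatorname{supp}\mu)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:distance}]
Let $(x',y')$ be a copy of $(x,y)$ over $\rho$, with direction $\theta'$. Put $z=(x,x')$ and $\zeta=(y,y')$. The form $|x|^2-|x'|^2$ is linearly equivalent to $q$, so $(z,\zeta)$ is a null pair of length $1$. Given either point, the plane $P$ is parametrized by $(\theta,\theta')$. In particular $G_1(w)=H(\theta_w,\theta'_w|\zeta)$.

Put $f(a)=H(x_a)$, $c(a)=H(z_a|\zeta)$ and $\Lambda_1=f-c$. Define $\Lambda_2$ in the same way, with the sides exchanged. Given $(\theta_a,\theta'_a,\zeta)$, the point $x_a$ determines the common distance at precision $a$, and hence $x'_a$. Therefore
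\[
c(a)\le G_1(a)+H(x_a|\theta_a,y)\le G_1(a)+f(a)-sa.
\]
Thus $G_i(w)\ge sw-\Lambda_i(w)$ for $i=1,2$. By symmetry we may assume that $M=\max\Lambda_1\ge\max\Lambda_2$. Then $M\ge0$, and
\begin{equation}\label{eq:deficit}
G_i(w)\ge sw-M\qquad(i=1,2;\ 0\le w\le1).
\end{equation}
Let $a$ be the largest point of $[0,1]$ at which $\Lambda_1(a)=M$. Since $I(x;y)=I(x';y')=0$,
\begin{equation}\label{eq:rho}
\begin{split}
H(\rho)&=I(x,y;x',y')=I(x;x')+I(y;y')+I(z;\zeta)\\
&\ge I(x_a;x'_a)+I(z_a;\zeta)+I(z;\zeta|z_a)\\
&=2f(a)-c(a)+I(z;\zeta|z_a).
\end{split}
\end{equation}
If $a=1$, this gives $H(\rho)\ge f(1)+M\ge s$, and we are done.

Suppose that $a<1$. We claim that the pair obtained by zooming into $\Gamma_{a,0}$ is non-degenerate. In every interval $(a,a+\beta)$, the set of $r$ with $\Lambda_1'(r)<0$ has positive measure. For such an $r$ there is $\eta>0$ such that, for small $w$,
\[
H(z_{r+w}|x_{r+w},z_r,\zeta)\ge c(r+w)-c(r)-\big(f(r+w)-f(r)\big)\ge\eta w.
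\]
Given $(x_{r+w},\zeta)$, the direction $\theta_{r+w}$ is known, and $\theta'_{r+w}$ determines $z_{r+w}$. Hence
\[
H(\theta'_{r+w}|\theta_{r+w},\theta'_r,z_a,\zeta)\ge\eta w.
\]
The same holds with $\theta$ and $\theta'$ exchanged. The two coordinate lines in the $(\theta,\theta')$-plane therefore show that $r-a$ is broad for side 1 of the zoomed pair. This proves the claim.

By \eqref{eq:zoom}, the profiles of the zoomed pair are at least $G_1(a+w)-c(a)$ and $G_2(w)$. By Theorem \ref{thm:incidence} and \eqref{eq:deficit}, there are $a'\ge a$ and $b'\ge0$, with $a'+b'\le1$, such that
\[
I(z;\zeta|z_a)\ge G_1(a')-c(a)+G_2(b')+1-a'-b'\ge s-2M-c(a).
\]
Substituting in \eqref{eq:rho}, we conclude that $H(\rho)\ge2\Lambda_1(a)+s-2M=s$.
\end{proof}

\end{document}
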